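\documentclass{amsart}
\usepackage{amssymb, mathtools}
\usepackage{enumerate}
\usepackage[breaklinks,colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\hin}[2]{\left\langle#1,#2\right\rangle}
\newcommand*{\dif}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\allowdisplaybreaks

\title[Quasi-harmonic spheres and conjugate points]{Quasi-harmonic spheres in manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Eells--Sampson theory does not extend to targets without conjugate points. For every closed Riemannian manifold $M$ of dimension at least three, there is a closed manifold with Anosov geodesic flow which contains a quasi-harmonic sphere and into which a harmonic map heat flow from $M$ blows up in finite time. There are also such targets for which a smooth Dirichlet problem on a Euclidean ball has no smooth solution, and its unique energy minimizer is singular.
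\end{abstract}

\maketitle

\section{Introduction}

In the terminology of Lin and Wang \cite{LW}, a \emph{quasi-harmonic sphere} in a Riemannian manifold $N$ is a nonconstant smooth map $v:\R^m\to N$, $m\ge3$, with
\begin{equation}\label{eq:qhs}
 \tau(v)=\frac12x\cdot\dif v,\qquad \int_{\R^m}\abs{\dif v}^2e^{-\abs x^2/4}<\infty.
\end{equation}
The first condition says that $v(x/\sqrt{-t})$ solves the harmonic map heat flow $\partial_tu=\tau(u)$ for $t<0$.

Let $N$ be closed. If $N$ has nonpositive curvature, then the heat flow from any closed manifold is smooth for all time (Eells and Sampson \cite{ES}), the Dirichlet problem has a smooth solution (Hamilton \cite{Ham}), and energy minimizing maps are smooth (Schoen and Uhlenbeck \cite{SU}). Lin and Wang \cite{LW} reduced the global regularity of the flow to the absence of harmonic and quasi-harmonic spheres. The curvature assumption has been weakened by means of strictly convex functions on the universal covering $\widetilde N$. Ding and Lin \cite{DL} required quadratic growth, Li and Zhu \cite{LZ} polynomial growth, and Li and Sun \cite{LS16} a bound of exponential type. Recently Li and Sun \cite{LS26} removed all growth conditions. They excluded quasi-harmonic spheres whenever $\widetilde N$ is convex supporting in the sense of Gordon \cite{Gor}, that is, whenever a strictly convex function exists near each compact set.

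The classical generalizations of nonpositive curvature are given by
\begin{align*}
 K\le0\quad\Longrightarrow\quad\text{no focal points}\quad\Longrightarrow\quad\text{no conjugate points},
\end{align*}
and both implications are strict \cite{Gul}. The results above cover targets without focal points, where the squared distance on $\widetilde N$ is strictly convex (see \cite[Lemma~2.1]{PSUZ}). By a theorem of Burns \cite{Bur}, they also cover surfaces without conjugate points. This paper concerns the remaining case, in which one only knows that any two points of $\widetilde N$ are joined by a unique geodesic.

Call a metric on a closed manifold \emph{Anosov} if its geodesic flow is Anosov. Such metrics have no conjugate points \cite{Kli} and form a $C^2$-open set \cite{Ano}. The main result is that the flow can blow up even for these targets.

\begin{theorem}\label{thm:flow}
For each $m\ge3$ there is an integer $n(m)$ with the following property. Let $M$ be a closed Riemannian $m$-manifold, let $p\in M$, and let $(N,g_0)$ be a closed hyperbolic manifold of dimension at least $n(m)$. Then $N$ carries a smooth Anosov metric $g$ for which there is a smooth harmonic map heat flow $u:M\times[-1,0)\to(N,g)$ with
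\begin{equation}\label{eq:rate}
 \frac{C^{-1}}{d(x,p)^2-t}\le\abs{\dif u(x,t)}^2\le\frac{C}{d(x,p)^2-t}
\end{equation}
for some $C>0$. As $\lambda\downarrow0$, the maps $u(\exp_p(\lambda x),\lambda^2t)$ converge smoothly on compact subsets of $\R^m\times(-\infty,0)$ to $v(x/\sqrt{-t})$, where $v$ is a quasi-harmonic sphere in $(N,g)$.
\end{theorem}

The two elliptic theorems fail as well. Write $B^d$ for the unit ball in $\R^d$.

\begin{theorem}\label{thm:dirichlet}
Let $(N,g_0)$ be a closed hyperbolic manifold of dimension at least $n(3)$. For every sufficiently large $d$, there are a smooth Anosov metric $g$ on $N$ and a smooth null-homotopic map $\omega:\partial B^d\to N$ such that:
\begin{enumerate}[(i)]
\item the map $\omega(x/\abs x)$ is discontinuous at the origin, and it is the unique energy minimizer in $H^1(B^d,N)$ with boundary value $\omega$;
\item no harmonic map in $C^2(\overline{B^d},N)$ has boundary value $\omega$.
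\end{enumerate}
\end{theorem}

In both theorems, $g$ can be taken equal to $g_0$ outside an arbitrarily small ball, and arbitrarily close to $g_0$ in $C^{0,\alpha}$ for any given $\alpha<1$. In Theorem~\ref{thm:dirichlet} the lower bound on $d$ depends on these choices. The dimension $n(m)$ comes from the Nash embedding theorem and is not optimized. We do not decide whether a homotopy class of maps from a \emph{closed} manifold into a target without conjugate points can fail to contain a harmonic map.

The closest geometric results are the recent examples of Amar \cite{Amar} and Lam \cite{Lam} of simple manifolds without strictly convex foliations. Lam's example contains a closed minimal submanifold, and Amar exploits the fact that simplicity is an integrated condition in which cancellation is possible. These examples show that the absence of conjugate points does not supply convex functions. However, neither the lack of convex functions nor a minimal submanifold by itself gives a singularity of a smooth flow or of a minimizer. Theorems~\ref{thm:flow} and~\ref{thm:dirichlet} show that such singularities do occur, and in closed targets. For blow-up into spheres and other rotationally symmetric targets, which have conjugate points, see \cite{CG,Fan,GKS}.

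\vspace{2ex}

Both theorems rest on the following deformation result.

\begin{theorem}\label{thm:deform}
Let $(N,g_0)$ be closed with negative sectional curvature, and let $\Sigma\subset N$ be a closed embedded submanifold with normal bundle $\nu\Sigma$. Let $A_s$, $0\le s\le1$, be a smooth family of sections of $\Sym^2T^*\Sigma\otimes\nu\Sigma$ such that $A_0$ is the second fundamental form and
\begin{equation}\label{eq:decrease}
 \partial_s\abs{A_s(X,X)}^2<0\qquad(0\ne X\in T\Sigma,\ 0\le s\le1).
\end{equation}
Then there is a smooth Anosov metric $g$ which equals $g_0$ at the points of $\Sigma$ and for which the second fundamental form of $\Sigma$ is $A_1$. It can be chosen equal to $g_0$ outside any given neighborhood of $\Sigma$, and arbitrarily close to $g_0$ in $C^{0,\alpha}$ for any given $\alpha<1$.
\end{theorem}

To prove it, we pass from $A_0$ to $A_1$ slowly in the logarithm of the distance to $\Sigma$, and add a small smoothed conical term. The focusing caused by the first change cancels to leading order along geodesics which pass $\Sigma$ quickly. The conical term absorbs the remainder.

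The applications use three ideas from elsewhere. The explicit profile $x/\sqrt{1+\abs x^2}$, with a polynomial target metric fitted to it, is of the type found by Glogi\'c, Kistner and Sch\"orkhuber \cite{GKS}. Solving first for the Gram tensor of a singular solution and then applying Nash's theorem follows the approach of Tao \cite{Tao} to wave systems. Replacing backward time by $\abs y^2/(2k)$, with $y\in\R^k$ and $k$ large, is the device of Perelman \cite[Section~6]{Per} and Davey \cite{Dav}. Here it turns a quasi-harmonic sphere into a minimizing tangent map.

\section{Local estimates}

In this section we assume the hypotheses of Theorem~\ref{thm:deform}, and scale $g_0$ so that its curvature is at most $-1$. The symbols $\nabla$, $D$, $R$ and $\abs{\,\cdot\,}$ refer to $g_0$.

Fix a small $r_0>0$. The normal exponential map identifies the $r_0$-neighborhood of $\Sigma$ with the set of $(x,y)$ such that $x\in\Sigma$, $y\in\nu_x\Sigma$ and $r:=\abs y<r_0$. The normal connection splits a tangent vector at $(x,y)$ into $(X,\eta)\in T_x\Sigma\oplus\nu_x\Sigma$. In these terms
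\begin{equation}\label{eq:fermi}
 g_0=\abs X^2+\abs\eta^2-2\hin{A_0(X,X)}y+O(r^2),
\end{equation}
where the remainder is a smooth tensor vanishing to second order on $\Sigma$.

Fix smooth functions $S,Z,\chi:\R\to[0,1]$ as follows.
\begin{itemize}
\item $S$ is nondecreasing, $S=0$ on $(-\infty,1]$, and $S=1$ on $[2,\infty)$.
\item $Z$ is nonincreasing, $Z=1$ on $(-\infty,0]$, $Z=0$ on $[3,\infty)$, $Z'<0$ on $[1,2]$, and $Z(2)=1/2$.
\item $\chi=1$ on $(-\infty,r_0/2]$, and $\chi=0$ on $[3r_0/4,\infty)$.
\end{itemize}
For small parameters $c,\delta>0$ put $\varepsilon=c^3$, $r_-=\delta e^{-2/\varepsilon}$, $r_+=\delta e^{-1/\varepsilon}$, and
\begin{align*}
 s(r)=S\left(\varepsilon\log\frac\delta r\right),\qquad
 \phi(r)=\int_0^rZ\left(\varepsilon\log\frac\delta{r'}\right)\dif r',\qquad \Phi(y)=\phi(\abs y).
\end{align*}
Thus $s$ varies only on $[r_-,r_+]$. The function $\Phi$ is smooth and convex on each fiber and vanishes near $y=0$. Also $0\le\phi'\le1$, and $\phi'\ge1/2$ for $r\ge r_-$. Set
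\begin{align*}
 G(x,r,X)&=-A_{s(r)}(X,X),\\
 P(x,y,X)&=\hin{G(x,r,X)+A_0(X,X)}y+c\chi(r)\Phi(y)\abs X^2,
\end{align*}
and define
\begin{equation}\label{eq:metric}
 g=g_0+E,\qquad E\bigl((X,\eta),(X,\eta)\bigr)=2P(x,y,X),
\end{equation}
with $E=0$ outside the tube. Near $\Sigma$, the tensor $g$ has the form \eqref{eq:fermi} with $A_1$ in place of $A_0$. Constants $C$ below do not depend on $c$, $\delta$, or the geodesic and vector field under consideration.

A \emph{geodesic} will mean a unit speed $g$-geodesic $\gamma:\R\to N$. While it is in the tube, we write $\gamma=(x(t),y(t))$ and trivialize $T\Sigma$ and $\nu\Sigma$ by parallel transport along $x(t)$. Then $\dot\gamma=(\dot x,\dot y)$, and $\abs{\dot x}^2+\abs{\dot y}^2\le2$ if $r_0,c,\delta$ are small. Write $G(t,r)=G(x(t),r,\dot x(t))$ and
\begin{align*}
 \ell=\left(r+\abs{\dot y}^2\right)^{1/2},\qquad
 Q(t,y)=\hin{\partial_rG(t,\abs y)}{\frac y{\abs y}},\qquad q(t)=Q(t,y(t)).
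\end{align*}
Let $\xi$ be a compactly supported, continuous, piecewise smooth vector field along $\gamma$, and let $\eta$ be its $\nu\Sigma$-component. Put
\begin{align*}
 \mathcal H=\abs{\dot x}^2\Phi''(y)(\eta,\eta)\ge0,\qquad
 \mathcal E=\abs\eta^2+\abs{\dot\eta}^2+\mathcal H,\qquad
 \norm\xi^2=\int_\R\abs\xi^2+\abs{D\xi}^2.
\end{align*}
We use $\ell$ only at times when $r<r_0/2$, and we set $q=\mathcal H=\mathcal E=0$ at all other times. Since $\xi\mapsto\eta$ is a fixed smooth bundle map,
\begin{equation}\label{eq:E}
 \int\mathcal E\le C\norm\xi^2+\int\mathcal H.
\end{equation}

\begin{prop}\label{prop:basic}
Let $\mu=c+\mathbf 1_{\set{r\le\delta}}$. If $c$ and $\delta$ are small, then
\begin{equation}\label{eq:C1}
 \abs E\le C(c+\delta),\qquad\abs{\nabla E}\le C\mu,
\end{equation}
and along every geodesic
\begin{equation}\label{eq:hessian}
 \frac12(\nabla^2_{\xi,\xi}E)(\dot\gamma,\dot\gamma)\ge q\abs\eta^2+\frac c2\mathcal H-C\mu\abs\xi^2.
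\end{equation}
There is $\Lambda\ge1$, independent of $c$ and $\delta$, such that while $r<r_0/2$,
\begin{gather}
 \abs{\ddot x}+\abs{\ddot y}\le\Lambda,\qquad\abs{\ddot y-G(t,r)}\le C(c+r),\label{eq:ode}\\
 \abs Q+\abs{\partial_tQ}+\abs y\abs{\partial_yQ}\le\frac{C\varepsilon}{\abs y},\label{eq:Q}
\end{gather}
and $\ell$ is $C$-Lipschitz in $t$.
\end{prop}

\begin{proof}
Put $G_j=(r\partial_r)^jG$ for $j=1,2$. Then $\abs{G_j}\le C\varepsilon^j\abs X^2$, and the same holds for the derivatives of $G_j$ in $x$. Use coordinates given by a chart of $\Sigma$ and an orthonormal frame of $\nu\Sigma$. The coefficients of $E$ and their $x$-derivatives are $O(r\mu)$. After one $y$-derivative they are $O(\mu)$, and after two they are $O(\mu/r)$. This proves \eqref{eq:C1}. The coordinate $y$-component of $\xi$ is $\eta+O(r\abs\xi)$, so
\begin{align*}
 \frac12(\nabla^2_{\xi,\xi}E)(\dot\gamma,\dot\gamma)=\partial_y^2P(x,y,\dot x)(\eta,\eta)+O(\mu\abs\xi^2).
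\end{align*}
For $r\ge r_0/2$ the first term is $O(c\abs\xi^2)$. For $0<r<r_0/2$ write $\hat y=y/r$ and $\eta=\eta_r\hat y+\eta_\perp$ with $\eta_\perp\perp y$. Differentiation gives
\begin{align*}
 \partial_y^2P(\eta,\eta)&=q\abs\eta^2+c\mathcal H+\frac1r\left(\hin{G_2}{\hat y}\eta_r^2+2\eta_r\hin{G_1}{\eta_\perp}\right),\\
 r\Phi''(\eta,\eta)&=r\phi''\eta_r^2+\phi'\abs{\eta_\perp}^2.
\end{align*}
The last term of the first line vanishes unless $r_-\le r\le r_+$. In that range $r\phi''\ge\varepsilon/C$ and $\phi'\ge1/2$, so its absolute value is at most
\begin{align*}
 \frac{C\abs{\dot x}^2}r\left(\varepsilon^2\eta_r^2+\varepsilon\abs{\eta_r}\abs{\eta_\perp}\right)\le C\sqrt\varepsilon\,\mathcal H\le\frac c2\mathcal H.
\end{align*}
This proves \eqref{eq:hessian}.

By \eqref{eq:C1}, the Christoffel symbols of $g$ are uniformly bounded. This gives the first bound in \eqref{eq:ode}, and hence $\abs{\partial_tG}\le C$, $\abs{\partial_tG_1}\le C\varepsilon$, and \eqref{eq:Q}. It also gives $\abs{(\ell^2)'}\le C\ell$ almost everywhere, so $\ell$ is $C$-Lipschitz. Finally, vary $y(t)$ in the energy of $\gamma$ while keeping $x(t)$ fixed. By \eqref{eq:fermi} and \eqref{eq:metric}, the Euler--Lagrange equation is
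\begin{align*}
 \ddot y=G+\hin{G_1}{\hat y}\hat y+c\phi'\abs{\dot x}^2\hat y+O(r),
\end{align*}
which gives the second bound in \eqref{eq:ode}.
\end{proof}

By \eqref{eq:decrease}, there are constants $b_0,b_1$ with $0<b_0\le\abs{A_s(X,X)}\le b_1$ for all unit vectors $X$ and all $s$. Call a time $t$ \emph{aligned} if
\begin{align*}
 \abs{\dot y}^2<3b_1r\qquad\text{and}\qquad\hin{(\partial_sA_s)(\dot x,\dot x)}y\ge0\quad\text{at }s=s(r).
\end{align*}
Since $G_1=\varepsilon S'\,(\partial_sA_s)(\dot x,\dot x)$, we have $q\ge0$ at aligned times.

\begin{prop}\label{prop:parabola}
Let $\gamma_j$ be geodesics for parameters $c_j,\delta_j\to0$, and let $t_j$ be times with $0<\ell_j:=\ell(t_j)\to0$. Along a subsequence, the curves
\begin{align*}
 Y_j(\sigma)=\ell_j^{-2}y(t_j+\ell_j\sigma)
\end{align*}
converge in $C^1_{\rm loc}(\R)$ to a curve $Y$. There is a vector $F\ne0$ such that $Y$ agrees with
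\begin{align*}
 Y_*(\sigma)=Y(0)+\sigma Y'(0)+\frac12\sigma^2F
\end{align*}
on $[0,\infty)$ or on $(-\infty,0]$. If no $t_j$ is aligned, then $Y=Y_*$ on $\R$, $\abs Y+\abs{Y'}>0$ everywhere, and $Y$ is not contained in the ray $[0,\infty)F$.
\end{prop}

\begin{proof}
The curves $Y_j$ are defined on intervals exhausting $\R$, with $\abs{Y_j(0)}+\abs{Y_j'(0)}^2=1$ and $\abs{Y_j''}\le\Lambda$. Hence a subsequence converges. Since $\abs{\dot x(t_j)}\to1$, we may assume that $G(t_j,\ell_j^2)\to F$ with $b_0\le\abs F\le b_1$. By \eqref{eq:ode} and the bounds on $\partial_tG$ and $G_1$,
\begin{align*}
 \abs{Y_j''(\sigma)-G(t_j,\ell_j^2)}\le C\left(c_j+\ell_j^2\abs{Y_j}+\ell_j\abs\sigma+\varepsilon_j\bigl|\log\abs{Y_j}\bigr|\right).
\end{align*}
So $Y''=F$ on $\set{Y\ne0}$. A zero of $Y$ at which $Y'\ne0$ is isolated, and $Y$ is $C^1$. Therefore $Y=Y_*$ on the largest interval about $0$ on which $\abs{Y_*}+\abs{Y_*'}>0$. Since $Y_*'$ has at most one zero, this interval contains one of the two half-lines. If it is not $\R$, then $Y_*=\frac12(\sigma-\sigma_0)^2F$ for some $\sigma_0$, and $Y_*$ lies in $[0,\infty)F$.

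It remains to show that if $Y_*$ lies in $[0,\infty)F$, then $t_j$ is aligned for large $j$. In that case $Y_*=(b+\frac12(\sigma-\sigma_0)^2)F$ with $b\ge0$. Thus $\abs{Y'(0)}^2\le2b_1\abs{Y(0)}$, and $Y(0)$ is a positive multiple of $F$. This gives the first condition. Moreover, at the times $t_j$ we have $y/r\to F/\abs F$ and $-A_{s(r)}(\dot x,\dot x)\to F$. By \eqref{eq:decrease}, $-\hin{\partial_sA_s(X,X)}{A_s(X,X)}$ has a positive lower bound on unit vectors. This gives the second condition.
\end{proof}

\begin{cor}\label{cor:time}
For each sufficiently small fixed $c$,
\begin{align*}
 \varkappa(\delta):=\sup_\gamma\abs{\set{t\in[0,1]:r(\gamma(t))\le\delta}}\to0\qquad(\delta\to0).
\end{align*}
\end{cor}

\begin{proof}
There are $K,\theta>0$ with the following property. If $c,\delta\le\theta$ and $0<\ell(t_0)\le\theta$, then $\ell(t_1)=2\ell(t_0)$ for some $t_1$ with $\abs{t_1-t_0}\le K\ell(t_0)$. Otherwise we take counterexamples with $K=j$ and $\theta=1/j$. Proposition~\ref{prop:parabola} shows that $\abs Y$ is unbounded, and the intermediate value theorem gives a contradiction.

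The zeros of $\ell$ are isolated, since $\ddot y=-A_1(\dot x,\dot x)\ne0$ there. Iterating the doubling property and summing a geometric series, we obtain for all small $L$
\begin{equation}\label{eq:growth}
 \ell(t_0)\le L\quad\Longrightarrow\quad\max_{\abs{t-t_0}\le3KL}\ell(t)\ge L.
\end{equation}

Fix $c\le\theta$, and suppose that the assertion fails for geodesics $\gamma_j$ with $\delta_j\to0$. By \eqref{eq:C1}, a subsequence converges in $C^1_{\rm loc}$ to a curve $\gamma$. The set $T=\set{t\in[0,1]:\gamma(t)\in\Sigma}$ has positive measure. The function $\ell$ of $\gamma$ is Lipschitz and vanishes at every nonisolated point of $T$. Hence $\ell(t)=o(\abs{t-t_0})$ at a density point $t_0$ of $T$. But \eqref{eq:growth} for $\gamma_j$ passes to the limit at $t_0$ for every small $L$, a contradiction.
\end{proof}

Let $\mathcal B$ be the set of times which are not aligned and at which $r<r_0/2$ and $\ell^2\ge r_-$. The conical term gives an inequality of Hardy type on this set.

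\begin{prop}\label{prop:hardy}
If $c$ and $\delta$ are small, then
\begin{equation}\label{eq:hardy}
 \int_{\mathcal B}\frac{\abs\eta^2}{\ell^2}\le C\int\mathcal E.
\end{equation}
\end{prop}

\begin{proof}
We claim that there are $K,\theta>0$ such that, if $c,\delta\le\theta$, $t_0\in\mathcal B$ and $\ell_0:=\ell(t_0)\le\theta$, then
\begin{equation}\label{eq:window}
 \abs{\eta(t_0)}^2\le K\ell_0\int_{I(t_0)}\mathcal E,
\end{equation}
where
\begin{align*}
 I(t_0)=\set{t:\abs{t-t_0}\le K\ell_0,\ \ell_0/K\le\ell(t)\le K\ell_0}.
\end{align*}

Suppose that this fails for $K=j$ and $\theta=1/j$ at times $t_j$, and apply Proposition~\ref{prop:parabola}. Put
\begin{align*}
 \eta_j(\sigma)=\frac{\eta(t_j+\ell_j\sigma)}{\abs{\eta(t_j)}},\qquad\Phi_j(Y)=\ell_j^{-2}\Phi(\ell_j^2Y).
\end{align*}
Since $\abs Y+\abs{Y'}>0$, every compact $\sigma$-interval corresponds to a subset of $I(t_j)$ for large $j$. On such an interval $\abs{\dot x}\to1$, and therefore
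\begin{equation}\label{eq:vanish}
 \int\abs{\eta_j'}^2+\Phi_j''(Y_j)(\eta_j,\eta_j)\dif\sigma\to0.
\end{equation}
Along a subsequence, $\eta_j$ tends locally uniformly to a constant unit vector $e$.

Where $\abs{Y_j}\ge1$ we have $r\ge\ell_j^2\ge r_-$, so $\phi'\ge1/2$ and $\Phi_j''(\eta_j,\eta_j)\ge\abs{(\eta_j)_\perp}^2/(2\abs{Y_j})$. By \eqref{eq:vanish}, $Y(\sigma)$ is parallel to $e$ for all large $\sigma$. Since $Y$ is a polynomial, this holds for all $\sigma$. After changing the sign of $\eta$, we may assume $e=F/\abs F$. As $Y$ is not contained in $[0,\infty)F$, there are $\sigma_1<\sigma_2$ with $\hin{Y(\sigma_1)}e<0$ and $\hin{Y(\sigma_2)}e>1$.

Let $p_j=\phi'(\ell_j^2\abs{Y_j})Y_j/\abs{Y_j}$ be the gradient of $\Phi_j$ at $Y_j$. Then $\abs{p_j}\le1$ and
\begin{equation}\label{eq:jump}
 \liminf_{j\to\infty}\,\hin{p_j}{\eta_j}\Big|_{\sigma_1}^{\sigma_2}\ge\frac12.
\end{equation}
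On the other hand,
\begin{align*}
 \int_{\sigma_1}^{\sigma_2}\Phi_j''(Y_j',Y_j')=\hin{p_j}{Y_j'}\Big|_{\sigma_1}^{\sigma_2}-\int_{\sigma_1}^{\sigma_2}\hin{p_j}{Y_j''}
\end{align*}
is bounded. The Cauchy--Schwarz inequality for $\Phi_j''\ge0$ and \eqref{eq:vanish} now give
\begin{align*}
 \hin{p_j}{\eta_j}\Big|_{\sigma_1}^{\sigma_2}=\int_{\sigma_1}^{\sigma_2}\Phi_j''(Y_j',\eta_j)+\hin{p_j}{\eta_j'}\to0.
\end{align*}
This contradicts \eqref{eq:jump} and proves \eqref{eq:window}.

If $t\in I(t_0)$, then $\abs{t-t_0}\le K^2\ell(t)$ and $1/\ell(t_0)\le K/\ell(t)$. Divide \eqref{eq:window} by $\ell_0^2$ and integrate in $t_0$. By Fubini's theorem, the part of the integral in \eqref{eq:hardy} where $\ell\le\theta$ is at most $2K^4\int\mathcal E$. The rest is at most $\theta^{-2}\int\mathcal E$.
\end{proof}

\begin{prop}\label{prop:cancel}
If $c$ and $\delta$ are small, then
\begin{equation}\label{eq:cancel}
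 \int q\abs\eta^2\ge-C\varepsilon\int\mathcal E.
\end{equation}
\end{prop}

\begin{proof}
Put $\kappa=\min\set{1/(100\Lambda),1/(12b_1),r_0/100}$. Call $t_*$ a \emph{passage time} if at this time
\begin{align*}
 w:=\abs{\dot y}>0,\qquad\hin y{\dot y}=0,\qquad r\le\kappa w^2.
\end{align*}
Its \emph{passage interval} is $J=[t_*-\kappa w,t_*+\kappa w]$. For $\abs{t-t_*}\le2\kappa w$, \eqref{eq:ode} gives
\begin{equation}\label{eq:passage}
 \abs{\dot y(t)-\dot y(t_*)}\le\frac w{50},\qquad r\le4\kappa\abs{\dot y}^2<\frac{r_0}2,\qquad\frac{\dif}{\dif t}\hin y{\dot y}>0.
\end{equation}
So there is no other passage time in this range, and the passage intervals are pairwise disjoint. By \eqref{eq:passage}, no time in $J$ is aligned. If $q\not\equiv0$ on $J$, then $r\ge r_-$ somewhere on $J$, and so $\ell^2\ge r_-$ everywhere on $J$. In that case $J\subset\mathcal B$.

Every time $t$ with $0<r\le\frac\kappa4\abs{\dot y}^2$ lies in a passage interval. Indeed, let $w_0=\abs{\dot y(t)}$. Then $\abs{\hin y{\dot y}}\le\kappa w_0^3/4$ at $t$, and the derivative of $\hin y{\dot y}$ is at least $\frac9{10}w_0^2$ within distance $\kappa w_0/3$ of $t$. Hence $\hin y{\dot y}$ has a zero $t_*$ within that distance, and $r(t_*)\le r(t)$. This is a passage time whose interval contains $t$.

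At a time outside the passage intervals with $q<0$, we therefore have $t\in\mathcal B$ and $\ell^2\le Cr$. By \eqref{eq:Q},
\begin{equation}\label{eq:slow}
 q\ge-C\varepsilon\ell^{-2}\mathbf 1_{\mathcal B}\qquad\text{outside the passage intervals}.
\end{equation}

Now consider one passage interval, with $t_*=0$ and $b=r(0)$. On $J$,
\begin{align*}
 \abs{y(t)}\ge\frac12(b+w\abs t),\qquad\abs{y(t)+y(-t)}\le2b+\Lambda t^2.
\end{align*}
By \eqref{eq:Q}, $\abs{Q(t,y_1)-Q(t,y_2)}\le C\varepsilon\abs{y_1-y_2}/\min\set{\abs{y_1},\abs{y_2}}^2$. Since $Q$ is odd in $y$ and $w\le2$, we obtain for $0<t\le\kappa w$
\begin{align*}
 \abs{q(t)+q(-t)}\le C\varepsilon\left(\frac b{(b+wt)^2}+\frac1{w^2}\right),\qquad\abs{q(\pm t)}\le\frac{C\varepsilon}{wt}.
\end{align*}
In particular $\abs{\int_Jq}\le C\varepsilon/w$. With $\eta^*=\max_J\abs\eta$ we have
\begin{gather*}
 \abs{\abs{\eta(t)}^2-\abs{\eta(0)}^2}\le2\eta^*\abs t^{1/2}\norm{\dot\eta}_{L^2(J)},\\
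 \frac{(\eta^*)^2}w\le C\int_J\frac{\abs\eta^2}{w^2}+\abs{\dot\eta}^2.
\end{gather*}
Since $\ell\le2w$ on $J$, it follows that
\begin{align*}
 \abs{\int_Jq\abs\eta^2}\le C\varepsilon\left(\frac{(\eta^*)^2}w+\frac{\eta^*}{\sqrt w}\norm{\dot\eta}_{L^2(J)}\right)\le C\varepsilon\int_J\frac{\abs\eta^2}{\ell^2}+\abs{\dot\eta}^2.
\end{align*}
Sum over the passage intervals on which $q\not\equiv0$, add \eqref{eq:slow}, and apply \eqref{eq:hardy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deform}]
Take $g$ as in \eqref{eq:metric}. It equals $g_0$ on $\Sigma$ and outside the tube, and the second fundamental form of $\Sigma$ is $A_1$. By \eqref{eq:C1} and interpolation, $g\to g_0$ in $C^{0,\alpha}$ as $c,\delta\to0$.

Let $\xi$ be $g$-orthogonal to the geodesic $\gamma$. The index form $\mathcal I$ of $g$ is the second derivative of the $g$-energy along any variation with field $\xi$. Using the variation $\exp^{g_0}_\gamma(\lambda\xi)$, we find
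\begin{align*}
 \mathcal I(\xi,\xi)={}&\int g(D\xi,D\xi)+g(R(\xi,\dot\gamma)\xi,\dot\gamma)\\
 &+\int2(\nabla_\xi E)(D\xi,\dot\gamma)+\frac12(\nabla^2_{\xi,\xi}E)(\dot\gamma,\dot\gamma).
\end{align*}
By the curvature bound and \eqref{eq:C1}, the first integral is at least $(1-C(c+\delta))\norm\xi^2$. The Sobolev inequality on unit intervals gives $\int_{\set{r\le\delta}}\abs\xi^2\le C\varkappa(\delta)\norm\xi^2$. Hence
\begin{align*}
 \int\mu\abs\xi\left(\abs\xi+\abs{D\xi}\right)\le C\left(c+\sqrt{\varkappa(\delta)}\right)\norm\xi^2.
\end{align*}
Combining this with \eqref{eq:hessian}, \eqref{eq:cancel} and \eqref{eq:E}, we obtain
\begin{align*}
 \mathcal I(\xi,\xi)\ge\left(1-C\left(c+\delta+\sqrt{\varkappa(\delta)}\right)\right)\norm\xi^2+\left(\frac c2-Cc^3\right)\int\mathcal H.
\end{align*}
Choose first $c$ and then $\delta$ small. By Corollary~\ref{cor:time},
\begin{equation}\label{eq:coercive}
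 \mathcal I(\xi,\xi)\ge\frac12\norm\xi^2.
\end{equation}
Thus $g$ has no conjugate points.

Let $V$ be a bounded normal Jacobi field along $\gamma$. Let $\psi_L$ be a cutoff with $\psi_L=1$ on $[-L,L]$, support in $[-2L,2L]$, and $\abs{\psi_L'}\le C/L$. Then
\begin{align*}
 \mathcal I(\psi_LV,\psi_LV)=\int(\psi_L')^2g(V,V)\to0\qquad(L\to\infty),
\end{align*}
so $V=0$ by \eqref{eq:coercive}. A closed manifold without conjugate points and without nonzero bounded normal Jacobi fields is Anosov, by Eberlein's theorem \cite{Ebe}.
\end{proof}

\section{A quasi-harmonic sphere in an Anosov target}

For a map $w$ from a Riemannian manifold with orthonormal frame $e_i$, put
\begin{align*}
 a[w]=\sum_i\dif w(e_i)\otimes\dif w(e_i).
\end{align*}
If $w$ takes values in $\Sigma$ and $\iota:\Sigma\to N$ is an isometric embedding with second fundamental form $A$, then
\begin{equation}\label{eq:composition}
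 \tau(\iota\circ w)=\dif\iota(\tau(w))+A(a[w]).
\end{equation}
Call a smooth section $a$ of $\Sym^2T\Sigma$ \emph{admissible} if it is everywhere positive semidefinite of rank at least two. This property is preserved under convex combination with a positive definite section.

\begin{lem}\label{lem:realize}
Let $(\Sigma,h)$ be a closed Riemannian manifold with an admissible tensor $a$. Let $(N,g_0)$ be a closed hyperbolic manifold whose dimension exceeds a bound depending only on $\dim\Sigma$. Then there are an Anosov metric $g$ on $N$ and an isometric embedding $\iota:(\Sigma,h)\to(N,g)$ with $A(a)=0$. The metric $g$ can be taken equal to $g_0$ outside an arbitrarily small ball, and arbitrarily close to $g_0$ in $C^{0,\alpha}$.
\end{lem}

\begin{proof}
Recall that a map into Euclidean space is \emph{free} if its first and second partial derivatives are linearly independent at each point. If $f$ is a Whitney embedding of $\Sigma$, then $f_1=\lambda(f,f\otimes f)$ is a free embedding. For small $\lambda>0$, the tensor $h-\dif f_1\cdot\dif f_1$ is a metric. By Nash's theorem \cite{Nash}, it is induced by a smooth map $f_2$ into an arbitrarily small ball of a Euclidean space whose dimension depends only on $\dim\Sigma$. Then $(f_1,f_2)$ is a free isometric embedding of $(\Sigma,h)$ in a small Euclidean ball.

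Place this ball in a horosphere and project to $N$. We obtain an isometric embedding $\iota$ into a small ball of $(N,g_0)$. By freeness, its second fundamental form $A_0:\Sym^2T\Sigma\to\nu\Sigma$ is injective. Let $\Pi$ be the orthogonal projection of $\nu\Sigma$ onto the line spanned by $A_0(a)$, and put $A_s=e^{-s}(1-s\Pi)A_0$. Then $A_1(a)=0$ and
\begin{align*}
 \abs{A_s(X,X)}^2=e^{-2s}\left(\abs{(1-\Pi)A_0(X,X)}^2+(1-s)^2\abs{\Pi A_0(X,X)}^2\right).
\end{align*}
For $X\ne0$, the tensor $X\otimes X$ is not a multiple of $a$, so the first term is positive. Hence \eqref{eq:decrease} holds and Theorem~\ref{thm:deform} applies.
\end{proof}

It remains to find singular solutions $w$ for which $a[w]$ is a scalar multiple of $a\circ w$, with $a$ admissible. For $m\ge3$ and $0\le\beta\le1$ put
\begin{align*}
 \Psi_\beta(f)=f^2-\frac{2m+5-3\beta}{4(m-1)}f^4+\frac{2-\beta}{2(m-1)}f^6,\qquad h_\beta=\dif f^2+\Psi_\beta(f)g_{\mathbb S^{m-1}},
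\end{align*}
where $f=\abs z$ and $z\in\R^m$. The tensor $h_\beta$ has polynomial coefficients in $z$. On $(0,1]$ we have $\Psi_\beta\ge\Psi_0$, and $\Psi_0/f^2$ decreases to $(2m-5)/(4m-4)>0$. So the $h_\beta$ are metrics on a fixed neighborhood of $\overline{B^m}$.

\begin{lem}\label{lem:model}
The map $U(x,t)=x/\sqrt{\abs x^2-t}$, $t<0$, is a harmonic map heat flow from $\R^m$ into $h_0$. For $\beta=1/k$, the map
\begin{align*}
 W(x,y)=\frac x\rho,\qquad\rho^2=\abs x^2+\frac{\abs y^2}{2k},
\end{align*}
is harmonic from $(\R^m\times\R^k)\setminus\set0$ into $h_\beta$. Moreover $a[W]=\rho^{-2}a_\beta(W)$, where
\begin{align*}
 a_\beta(z)=(I-z\otimes z)^2+\frac\beta2(1-\abs z^2)z\otimes z.
\end{align*}
\end{lem}

\begin{proof}
Let $\sigma=-t$ and $\beta=0$ in the first case. Let $\sigma=\abs y^2/(2k)$ in the second, so that $\Delta\sigma=1$ and $\abs{\nabla\sigma}^2=2\beta\sigma$. Both maps have the form $f(r,\sigma)x/r$ with $r=\abs x$ and $f=r/\sqrt{r^2+\sigma}$. For $r>0$, both equations reduce to
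\begin{align*}
 r^2f_{rr}+(m-1)rf_r+r^2f_\sigma+2\beta r^2\sigma f_{\sigma\sigma}=\frac{m-1}2\Psi_\beta'(f).
\end{align*}
The four terms on the left are
\begin{align*}
 -3f^3(1-f^2),\qquad(m-1)f(1-f^2),\qquad-\frac12f^3,\qquad\frac32\beta f^3(1-f^2),
\end{align*}
and their sum is the right side. The equations hold at $r=0$ by continuity. The formula for $a[W]$ follows from $\partial_{x_i}W=\rho^{-1}(e_i-W_iW)$ and $\partial_\sigma W=-W/(2\rho^2)$.
\end{proof}

The next lemma places the singularity of $U$ on an arbitrary closed domain. The target is space-time itself, blown up at the singular point.

\begin{lem}\label{lem:spacetime}
Let $(M,g_M)$ be closed of dimension $m\ge3$, and let $p\in M$. Let $\vartheta$ be a smooth function which equals $d(\cdot,p)^2$ near $p$ and is positive away from $p$. Then there are a closed Riemannian $(m+1)$-manifold $(\Sigma,h)$, an admissible tensor $a$, and a harmonic map heat flow $w:M\times[-1,0)\to\Sigma$ with
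\begin{equation}\label{eq:aw}
 a[w]=(\vartheta-t)^{-1}a\circ w.
\end{equation}
Moreover, there is a smooth embedding $j:\overline{B^m}\to\Sigma$ such that
\begin{align*}
 w(\exp_p(\lambda x),\lambda^2t)\to j(U(x,t))\qquad\text{in }C^\infty_{\rm loc}(\R^m\times(-\infty,0))\text{ as }\lambda\downarrow0.
\end{align*}
\end{lem}

\begin{proof}
\noindent\textbf{Step 1. A linear equation for the target metric.}

For a time-dependent symmetric $2$-tensor $T$ on an open part of $M$, define a symmetric tensor on space-time by
\begin{gather*}
 \widehat T=T+b\otimes\dif t+\dif t\otimes b+e\dif t^2,\\
 b=\Div T-\frac12\dif\tr T,\qquad e=\Div b-\frac12\partial_t\tr T.
\end{gather*}
Here $\Div$, $\tr$ and the differential in $b$ are taken on $(M,g_M)$. Let $w(x,t)$ be any smooth map into a manifold with metric $h$, and let $T$ be the spatial part of the space-time pullback $w^*h$. Then
\begin{align*}
 \hin{\tau(w)}{\dif w}&=\Div T-\frac12\dif\tr T,\\
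 \hin{\tau(w)}{\partial_tw}&=\Div\hin{\partial_tw}{\dif w}-\frac12\partial_t\tr T.
\end{align*}
Hence $w^*h=\widehat T$ if and only if $\partial_tw-\tau(w)$ is orthogonal to the image of the space-time differential of $w$. In particular, every heat flow satisfies $w^*h=\widehat T$. Conversely, wherever $\widehat T$ is positive definite, the identity map of space-time is a heat flow into the metric $\widehat T$.

\vspace{2ex}
\noindent\textbf{Step 2. The blown-up space-time.}

Let $\Omega=\set{(x,t)\in M\times\R:t<\vartheta(x)}$ and $\rho=\sqrt{\vartheta-t}$. Use normal coordinates $x$ at $p$, and put $z=x/\rho$. For small $\rho_0>0$, glue the cylinder $\mathcal C=\set{(z,\rho):\abs z<2,\ \abs\rho<\rho_0}$ to $\Omega$ along $\set{\rho>0}$ by
\begin{align*}
 x=\rho z,\qquad t=\rho^2(\abs z^2-1).
\end{align*}
As $\rho\downarrow0$ these points tend to $(p,0)\notin\Omega$, so the result is a Hausdorff manifold $\mathcal X$. The closure $\mathcal D$ of $M\times[-1,0)$ in $\mathcal X$ is compact. It is obtained from $M\times[-1,0]$ by replacing $(p,0)$ with the ball $\mathcal F=\set{\rho=0,\ \abs z\le1}$. On $\mathcal C\cap\set{\rho>0}$,
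\begin{gather}
 \rho\partial_{x_i}=\partial_{z_i}-z_i\,z\cdot\partial_z+z_i\rho\partial_\rho,\qquad2\rho^2\partial_t=z\cdot\partial_z-\rho\partial_\rho,\label{eq:fields}\\
 \dif x_i=z_i\dif\rho+\rho\dif z_i,\qquad\rho^{-1}\dif t=2(\abs z^2-1)\dif\rho+2\rho\,z\cdot\dif z.\label{eq:forms}
\end{gather}
By \eqref{eq:fields}, the tensor $a=\rho^2g_M^{-1}$ extends smoothly to $\mathcal X$. It is positive semidefinite of rank at least $m-1$, and so it is admissible.

Let $\mathcal O^k=\rho^kC^\infty(\mathcal C)$. By \eqref{eq:fields}, $\partial_{x_i}$ maps $\mathcal O^k$ to $\mathcal O^{k-1}$, and $\partial_t$ maps $\mathcal O^k$ to $\mathcal O^{k-2}$. Call a symmetric tensor \emph{mild} if its $\dif x\dif x$, $\dif x\dif t$ and $\dif t^2$ coefficients lie in $\mathcal O^0$, $\mathcal O^{-1}$ and $\mathcal O^{-2}$ respectively. By \eqref{eq:forms}, a mild tensor extends smoothly to $\mathcal C$, and it is a multiple of $\dif\rho^2$ at each point of $\set{\rho=0}$.

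\vspace{2ex}
\noindent\textbf{Step 3. A positive solution.}

Let $T_1$ be the spatial part of $z^*h_0$. Its coefficients lie in $\mathcal O^{-2}$. If $\widehat T_1$ is formed with the Euclidean metric, then $\widehat T_1=z^*h_0$. This holds for $t<0$ by Lemma~\ref{lem:model} and Step~1, and for all $t<\abs x^2$ by analyticity. In normal coordinates $(g_M)_{ij}-\delta_{ij}\in\mathcal O^2$, and the Christoffel symbols lie in $\mathcal O^1$. Passing to $g_M$ therefore changes $b$ by terms in $\mathcal O^{-1}$ and $e$ by a term in $\mathcal O^{-2}$. So, with respect to $g_M$, the tensor $\widehat T_1-z^*h_0$ is mild.

For $T=\psi g_M$ we have
\begin{align*}
 b=\left(1-\frac m2\right)\dif\psi,\qquad e=\left(1-\frac m2\right)\Delta\psi-\frac m2\partial_t\psi.
\end{align*}
Take $T_2=-\abs z^2g_M$. Then $\widehat T_2$ is mild and $e=m(m-2)\rho^{-2}$ on $\set{x=0}$. Hence
\begin{align*}
 \widehat T_2=4m(m-2)\dif\rho^2\qquad\text{at }(z,\rho)=(0,0).
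\end{align*}
Take $T_3=e^{-2t}g_M$. Then $\widehat T_3=e^{-2t}(g_M+m\dif t^2)$ is smooth on $\mathcal X$ and positive definite on $\Omega$. It equals $\abs z^2\dif\rho^2$ on $\mathcal F$.

Let $\zeta(x)$ be a cutoff which equals $1$ near $p$ and is supported in the coordinate ball where $\vartheta=\abs x^2$. Put $T_0=\zeta(T_1+\Lambda_1T_2)$. Then $\widehat T_0$ is smooth near $\mathcal D$, and at each point of $\mathcal F$ it is $h_0$ plus a multiple of $\dif\rho^2$. Choose $\Lambda_1$ so large that it is positive definite at $(z,\rho)=(0,0)$. At every point of $\mathcal D$, the form $\widehat T_0$ is now positive definite on the kernel of $\widehat T_3\ge0$. By compactness,
\begin{align*}
 h=\widehat T_0+\Lambda_2\widehat T_3
\end{align*}
is positive definite near $\mathcal D$ if $\Lambda_2$ is large.

\vspace{2ex}
\noindent\textbf{Step 4. Closing up.}

Let $\Sigma$ be the double of a small compact neighborhood of $\mathcal D$ with smooth boundary. Using a partition of unity, extend $h$ and $a$ from a smaller neighborhood to a metric and an admissible tensor on $\Sigma$. Let $w$ be the inclusion of $M\times[-1,0)$. Since $T\mapsto\widehat T$ is linear, Step~1 shows that $w$ is a heat flow. Equation \eqref{eq:aw} is the definition of $a$. In the coordinates $(z,\rho)$,
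\begin{align*}
 w(\exp_p(\lambda x),\lambda^2t)=\left(U(x,t),\lambda\sqrt{\abs x^2-t}\right),
\end{align*}
which gives the last assertion with $j(z)=(z,0)$.
\end{proof}

We can now prove the result on the Dirichlet problem. The use of Hardy's inequality is that of J\"ager and Kaul \cite{JK} for the equator map.

\begin{proof}[Proof of Theorem~\ref{thm:dirichlet}]
Take $m=3$, and regard a neighborhood of $\overline{B^3}$ as a subset of $\Sigma=\mathbb S^3$. With a fixed cutoff, extend $h_\beta$ and $a_\beta$ to $\Sigma$, smoothly in $\beta$, so that each $h_\beta$ is a metric and $a_0$ is admissible. Lemma~\ref{lem:realize} gives an Anosov metric $g_*$ on $N$ and an isometric embedding $\iota$ of $(\Sigma,h_0)$ with $A(a_0)=0$.

Extend $h_\beta-h_0$ to a tensor supported near $\iota(\Sigma)$ and add it to $g_*$. This gives metrics $\bar g_\beta$ which induce $h_\beta$ and tend to $g_*$ in $C^\infty$ as $\beta\to0$. Let $\bar A_\beta$ be their second fundamental forms. The normal fields
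\begin{align*}
 H_\beta=\frac{\bar A_\beta(a_\beta)}{\tr_{h_\beta}a_\beta}
\end{align*}
tend to zero in $C^\infty$. Choose functions $\psi_\beta\to0$ in $C^\infty$, supported near $\iota(\Sigma)$, which vanish on $\iota(\Sigma)$ and have $\bar g_\beta$-gradient $H_\beta$ there. The metric $g=e^{2\psi_\beta}\bar g_\beta$ still induces $h_\beta$. Its second fundamental form is $\bar A_\beta-h_\beta\otimes H_\beta$, which annihilates $a_\beta$. For small $\beta$, the metric $g$ is Anosov.

Let $\beta=1/k$ and $d=k+3$, and write $X=(x,y)\in\R^d$. By Lemma~\ref{lem:model} and \eqref{eq:composition}, $u_0=\iota\circ W$ is a nonconstant harmonic map from $\R^d\setminus\set0$ to $(N,g)$, homogeneous of degree zero. Since $\rho^2\ge\abs X^2/(2k)$,
\begin{equation}\label{eq:cone}
 \abs{\dif u_0}^2=\rho^{-2}\tr_{h_\beta}a_\beta\le\frac{Ck}{\abs X^2}.
\end{equation}
Here and below $C$ is independent of $k$. Let $\omega$ be the restriction of $u_0$ to $\partial B^d$. It is null-homotopic because it factors through $\overline{B^3}$.

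Fix a free isometric embedding of $(N,g_*)$ in a Euclidean space, as in the proof of Lemma~\ref{lem:realize}. By the perturbation theorem of Nash \cite{Nash} (see also \cite{Gun}), metrics converging smoothly to $g_*$ are induced by embeddings converging to this one in $C^2$. We use these embeddings for the metrics $g$. For all large $k$ their second fundamental forms are bounded by $C$. Moreover, for any two points $n,n'$ of the image, the component of $n'-n$ normal at $n$ has length at most $C\abs{n'-n}^2$.

The map $u_0$ is weakly harmonic on $B^d$, since a point has zero capacity. Also $\Delta u_0$ is normal to $N$, and $\abs{\Delta u_0}\le C\abs{\dif u_0}^2$. Let $u\in H^1(B^d,N)$ have boundary value $\omega$, and put $\varphi=u-u_0\in H^1_0\cap L^\infty$. By \eqref{eq:cone} and Hardy's inequality,
\begin{align*}
 \int_{B^d}\abs{\dif u}^2-\int_{B^d}\abs{\dif u_0}^2
 &=\int_{B^d}\abs{\dif\varphi}^2-2\hin{\Delta u_0}\varphi\\
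 &\ge\int_{B^d}\abs{\dif\varphi}^2-Ck\frac{\abs\varphi^2}{\abs X^2}
 \ge\left(1-\frac{4Ck}{(k+1)^2}\right)\int_{B^d}\abs{\dif\varphi}^2.
\end{align*}
For large $k$ the last coefficient is positive. This proves (i).

Suppose that $u\in C^2(\overline{B^d},N)$ is harmonic with boundary value $\omega$. The Pohozaev identity gives
\begin{align*}
 (d-2)\int_{B^d}\abs{\dif u}^2=\int_{\partial B^d}\abs{\dif\omega}^2-\abs{\partial_ru}^2\le\int_{\partial B^d}\abs{\dif\omega}^2=(d-2)\int_{B^d}\abs{\dif u_0}^2.
\end{align*}
By (i), $u=u_0$, which is discontinuous. This proves (ii).
\end{proof}

We end with the blow-up of the heat flow.

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Take $(\Sigma,h)$, $a$, $w$ and $j$ from Lemma~\ref{lem:spacetime}. Let $n(m)$ be large enough for Lemma~\ref{lem:realize} to apply in all dimensions up to $m+1$. Take $g$ and $\iota$ from that lemma, and put $u=\iota\circ w$. By \eqref{eq:composition} and \eqref{eq:aw},
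\begin{align*}
 \tau(u)=\dif\iota(\tau(w))+(\vartheta-t)^{-1}A(a)=\dif\iota(\partial_tw)=\partial_tu.
\end{align*}
Moreover $\abs{\dif u}^2=(\vartheta-t)^{-1}(\tr_ha)\circ w$. The function $\tr_ha$ is positive on the compact manifold $\Sigma$, and $\vartheta$ is comparable to $d(\cdot,p)^2$. This proves \eqref{eq:rate}.

The rescalings of $u$ at $(p,0)$ converge smoothly to $v(x/\sqrt{-t})$, where
\begin{align*}
 v(x)=\iota\circ j\left(\frac x{\sqrt{1+\abs x^2}}\right).
\end{align*}
The rescaled domain metrics converge smoothly to the Euclidean metric, so the limit is a heat flow on $\R^m$. The map $v$ is injective and has bounded differential. Hence it satisfies \eqref{eq:qhs} and is a quasi-harmonic sphere.
\end{proof}

\end{document}
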